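\documentclass[reqno]{amsart}
\usepackage[left=3.1cm,right=3.1cm,bottom=4cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\renewcommand{\d}{\text{\rm d}}
\newcommand{\mc}{\mathcal}
\newcommand{\hf}{\tfrac12}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Gram's law and sign uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{11M06, 11M26, 26D10, 41A55}
\keywords{Gram's law, Riemann zeta-function, sign uncertainty, quadrature formulas, mollifiers.}

\begin{abstract}
Gram's law is the observation that the interval between two consecutive Gram points tends to contain exactly one zero of $\zeta(\frac12+it)$. It is known to fail for a positive proportion of the intervals, and it has been an open question whether it holds infinitely often. We prove, unconditionally, that it holds for a positive proportion of the intervals. The proof uses a quadrature argument resembling the one behind the sign uncertainty principle in de Branges spaces.
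\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\vartheta(t)=\arg\big(\pi^{-it/2}\,\Gamma(\frac14+\frac{it}{2})\big)$ be the Riemann--Siegel phase, taken continuous with $\vartheta(0)=0$. Hardy's function
$$Z(t):=e^{i\vartheta(t)}\zeta(\hf+it)$$
is real on $\R$, and its real zeros are the ordinates of the zeros of $\zeta$ on the critical line. The phase is increasing for $t\ge 7$, and the {\it Gram points} $g_0<g_1<\ldots$ are the solutions of $\vartheta(g_n)=\pi n$ in this range. There are asymptotically $\frac{T}{2\pi}\log T$ of them in $[T,2T]$, so their spacing is the mean spacing of the zeros.

\smallskip

In 1903, Gram \cite{Gram} observed that the first zeros of $Z$ alternate with these points. One says that {\it Gram's law} holds for the interval $(g_n,g_{n+1}]$ if it contains exactly one zero of $Z$. The name is due to Hutchinson \cite{Hut}, who also found the first exceptions. Titchmarsh proved that the law fails infinitely often \cite{T35}, and that $Z(g_n)Z(g_{n+1})<0$ infinitely often \cite{T34}. The latter gives infinitely many intervals with an odd number of zeros. Through the work of Selberg \cite{Sel}, Fujii \cite{Fuj}, Korolev \cite{Kor} and Trudgian \cite{Tru}, we know that a positive proportion of the Gram intervals contain no zero of $Z$, and that a positive proportion contain at least one (the {\it weak Gram law}).

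\smallskip

Random matrix models predict that Gram's law holds for about $66\%$ of the intervals \cite{Fuj,HH}. Nevertheless, the following question was left open in \cite{Tru} and, to our knowledge, has remained so.

\smallskip

\noindent{\it Problem}: Does Gram's law hold infinitely often? Does it hold for a positive proportion of the Gram intervals?

\smallskip

Much more is known about the position of the zeros relative to each other. A positive proportion of them are simple and on the critical line \cite{Lev,HB}. Very recently there has been progress on isolated zeros and on runs of moderate gaps \cite{ARTZ,Lam}, and on small gaps \cite{BH,DPC}. Statements of this kind do not answer the question. For example, a sequence that lies alternately just to the right and just to the left of the Gram points is simple and almost perfectly spaced, yet it violates Gram's law in every interval.

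\subsection{The success of Gram's law}
Our main result answers both questions affirmatively, with no unproved hypothesis. It applies to every level set of the phase. From now on we let $0\le\phi<\pi$ and define $g_n=g_n(\phi)>7$ by
$$\vartheta(g_n)=\pi n+\phi .$$
The classical Gram points correspond to $\phi=0$. We write $\ell_n:=g_{n+1}-g_n$, and we always count zeros with multiplicity.

\begin{theorem}[Gram's law]\label{Thm1}
There are absolute constants $c,\delta>0$ with the following property. For all large $T$ and all $0\le \phi<\pi$, there are at least $c\,T\log T$ intervals $[g_n,g_{n+1}]\subset[T,2T]$ such that $\zeta(\sigma+it)$ has exactly one zero in the rectangle
$$|\sigma-\hf|\le\delta\ell_n,\qquad g_n-\delta\ell_n\le t\le g_{n+1}+\delta\ell_n .$$
This zero is simple, lies on the critical line, and has its ordinate in $[g_n+\delta\ell_n,\,g_{n+1}-\delta\ell_n]$. In particular, Gram's law holds for a positive proportion of the Gram intervals.
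\end{theorem}

\noindent{\sc Remarks}: (i) Gram's law is sometimes formulated with the ordinates of all non-trivial zeros. Theorem \ref{Thm1} does not exclude zeros farther from the critical line. It gives a positive proportion for that formulation as well if almost all zeros are on the line, and in particular under the Riemann hypothesis.

\smallskip

\noindent (ii) We have not computed $c$, and we do not expect the method to approach the conjectured proportion. The argument does not determine the sign of $(-1)^nZ(g_n)$ on the intervals it finds.

\subsection{Sign uncertainty at the Gram points}\label{Sub_method}
The plan of the proof has a parallel in the work of Carneiro, Ismoilov and Ramos \cite{CIR}, who determined how early a function of exponential type with non-positive integral can become non-negative. Two steps of their work are relevant here. In \cite[\S 3.1.3]{CIR}, surplus sign changes are absorbed into a non-negative term, so that only one remains. In \cite[\S 3.3]{CIR}, the integral is rewritten as a sum with positive weights over a level set, modulo $\pi$, of the phase function of a de Branges space. A negative integral then forces a negative value at one of these nodes.

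\smallskip

Our proof has analogues of both steps, with $\vartheta$ as the phase. Since $Z$ is not of exponential type, the theorems of \cite{CIR} do not apply directly, and each step needs its own proof. For the first one, consider the quadratic functional
\begin{equation}\label{defJ}
\mc J(Y):=Y(-\hf)\,Y(\hf)+\frac{1}{5\pi^5}\int_{-1/2}^{1/2}\big(Y'''(u)+\pi^2Y'(u)\big)^2\,\d u .
\end{equation}

\begin{theorem}[One sign change]\label{Thm2}
Let $Y:[-\hf,\hf]\to\R$ be real analytic. If $\mc J(Y)<0$, then $Y$ has exactly one zero in $[-\hf,\hf]$. This zero is simple and is not an endpoint.
\end{theorem}

For the second step, let $T$ be large and put
$$L:=\log T,\qquad h:=\frac{2\pi}{L},\qquad y:=T^{1/9}.$$
We use a mollifier of Levinson's type \cite{Lev},
\begin{equation}\label{defM}
M(s):=\sum_{n\le y}\frac{a(n)}{n^s},\qquad a(n):=\mu(n)\left(\frac{\log(y/n)}{\log y}\right)^{3},
\end{equation}
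and we set $a(n)=0$ for $n>y$. Our nodes are the points $t_n\in(g_n,g_{n+1})$ with $\vartheta(t_n)=\pi(n+\hf)+\phi$. Fix a smooth function $\Phi:\R\to[0,1]$, not identically zero and supported in $[\frac54,\frac74]$, and define
$$\omega_n:=\frac{\pi\,\Phi(t_n/T)}{\vartheta'(t_n)},\qquad \Omega:=T\int_\R\Phi(x)\,\d x,\qquad Y_n(u):=\big|M(\hf+it_n)\big|\,Z(t_n+hu).$$
Only indices with $\omega_n>0$ will be considered. The mollifier in $Y_n$ does not depend on $u$, so it creates no sign changes.

\begin{theorem}[Quadrature]\label{Thm3}
Uniformly in $\phi$ and in complex $u,v$ with $|u|,|v|\le2$, we have
$$\sum_n\omega_n\,Y_n(u)\,Y_n(v)=\Omega\,K(u,v)+O(T/L),$$
where
\begin{equation}\label{defK}
K(u,v):=\cos\pi(u-v)+\left(\frac{81}{5}+\frac{4\pi^2}{63}\,uv\right)\frac{\sin\pi(u-v)}{\pi(u-v)} .
\end{equation}
\end{theorem}

The shape of \eqref{defK} explains our choices. The last factor is the reproducing kernel of the Paley--Wiener space, and it vanishes at the pair of consecutive nodes $(u,v)=(-\hf,\hf)$. The mollifier contributes the cosine, which equals $-1$ there and is annihilated by the differential operator in \eqref{defJ}. In Section \ref{Sec4} we check that the mean of $\mc J(Y_n)$ is negative, which already shows that Gram's law holds infinitely often. A fourth moment estimate then gives the positive proportion.

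\smallskip

Two older ideas also enter. Mollifying in order to detect a positive proportion of sign changes is due to Selberg \cite{Sel42}. Combining a Wirtinger-type inequality with moments of $Z$ and its derivatives is due to Hall \cite{Hall}, and Bui and Milinovich \cite{BM} inserted a Dirichlet polynomial into Hall's method to find large gaps. The arithmetic input consists of two known mean value theorems, stated as Lemmas \ref{Lem_second} and \ref{Lem_fourth}.

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ for some constant $C$. Such constants may depend on $\Phi$ and on parameters declared fixed, but never on $T$, $n$ or $\phi$. The letter $p$ denotes a prime.

\section{Surplus zeros: proof of Theorem \ref{Thm2}}

\subsection{Preliminaries}
A function with three zeros in a short interval cannot be large at both endpoints unless its third derivative is large.

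\begin{lemma}\label{Lem_three}
If $W:[-1,1]\to\R$ is real analytic and has at least three zeros, then
$$|W(-1)\,W(1)|\le\frac1{40}\int_{-1}^1W'''(x)^2\,\d x .$$
\end{lemma}

\begin{proof}
Let $x_1\le x_2\le x_3$ be three of the zeros. By Rolle's theorem there are points
$$x_1\le q_1\le r\le q_2\le x_3\qquad\text{with}\qquad W'(q_1)=W'(q_2)=W''(r)=0 .$$
For $x\ge r$ we have $|W''(x)|\le U(x):=\int_r^x|W'''|$. Hence, for $x\ge q_2$, we have $|W'(x)|\le\int_r^xU$. Integrating from $x_3$ to $1$ and applying the Cauchy--Schwarz inequality, we get
$$|W(1)|\le\int_r^1\!\int_r^xU(s)\,\d s\,\d x=\int_r^1\frac{(1-x)^2}{2}\,|W'''(x)|\,\d x\le\left(\frac{(1-r)^5}{20}\,I_+\right)^{1/2},$$
where $I_+:=\int_r^1(W''')^2$. By symmetry, $|W(-1)|\le\big((1+r)^5I_-/20\big)^{1/2}$ with $I_-:=\int_{-1}^r(W''')^2$. Therefore
$$|W(-1)\,W(1)|\le\frac{(1-r^2)^{5/2}}{20}\sqrt{I_-I_+}\le\frac{I_-+I_+}{40},$$
as claimed.
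\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
Since $\mc J(Y)<0$, we have $Y(-\hf)Y(\hf)<0$. Thus $Y$ has an odd number of zeros, none at an endpoint. Suppose that it has at least three. Put $x=\tan(\pi u/2)$ and define $W$ on $[-1,1]$ by
$$Y(u)=\cos^2(\pi u/2)\,W(x).$$
Then $W$ has at least three zeros and $Y(\pm\hf)=\hf W(\pm1)$. Moreover,
$$Y'''(u)+\pi^2Y'(u)=\Big(\frac\pi2\Big)^3(1+x^2)^2\,W'''(x).$$
Indeed, both sides are linear differential operators of order three applied to $W$, and they have the same leading coefficient. Both annihilate $W=1,x,x^2$, because the corresponding functions $Y$ lie in the span of $1$, $\cos\pi u$ and $\sin\pi u$. Since $\d u=\frac2\pi(1+x^2)^{-1}\d x$, Lemma \ref{Lem_three} gives
\begin{align*}
\int_{-1/2}^{1/2}\big(Y'''+\pi^2Y'\big)^2\,\d u&=\Big(\frac\pi2\Big)^5\int_{-1}^1(1+x^2)^3\,W'''(x)^2\,\d x\\
&\ge 40\Big(\frac\pi2\Big)^5|W(-1)W(1)|=5\pi^5\,\big|Y(-\hf)Y(\hf)\big| .
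\end{align*}
This implies $\mc J(Y)\ge0$, a contradiction. \qed

\section{Quadrature on the level sets of the phase: proof of Theorem \ref{Thm3}}

\subsection{Preliminaries}

\subsubsection{The phase}
The functions $\vartheta$ and $Z$ extend holomorphically to the half-plane ${\rm Re}(z)>0$, where the functional equation reads
\begin{equation}\label{FE}
Z(z)=e^{i\vartheta(z)}\zeta(\hf+iz)=e^{-i\vartheta(z)}\zeta(\hf-iz).
\end{equation}
By Stirling's formula, for $z$ within distance $1$ of $[T,2T]$ and fixed $r\ge2$,
\begin{equation}\label{Stirling}
2\vartheta'(z)=L+O(1)\qquad\text{and}\qquad\vartheta^{(r)}(z)\lesssim T^{1-r}.
\end{equation}
In particular $t_{n+1}-t_n=h\,(1+O(1/L))$. Comparing with a Riemann sum, we find
\begin{equation}\label{weights}
\omega_n\lesssim1/L\qquad\text{and}\qquad\sum_n\omega_n=\Omega+O(T/L).
\end{equation}

\subsubsection{The coefficients of the mollifier}
For fixed $A\ge1$, consider the complex measure
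$$\d\kappa(z):=\frac{6}{(\log y)^3}\,\frac{y^z}{z^4}\,\frac{\d z}{2\pi i}\qquad\text{on the line }\ {\rm Re}(z)=A/L .$$
Mellin inversion and direct estimation give, for every $n\ge1$,
\begin{equation}\label{Mellin}
a(n)=\mu(n)\int n^{-z}\,\d\kappa(z),\qquad\int|\d\kappa(z)|\lesssim1,\qquad\int|z|^2\,|\d\kappa(z)|\lesssim L^{-2}.
\end{equation}
The last bound is the reason for the exponent $3$ in \eqref{defM}. The Euler products that arise from \eqref{Mellin} will be estimated as follows.

\begin{lemma}\label{Lem_Euler}
Fix $j,k\ge0$. Let $s_1,\ldots,s_j$ and $s_1',\ldots,s_k'$ have real parts at least $1/L$, and suppose that
$$E_p=1+\sum_{i=1}^jp^{-1-s_i}-\sum_{i=1}^kp^{-1-s_i'}+O(p^{-3/2})$$
for all $p$. Then $\prod_pE_p\lesssim L^j\,|s_1'\cdots s_k'|$.
\end{lemma}

\begin{proof}
The product equals $\prod_i\zeta(1+s_i)\prod_i\zeta(1+s_i')^{-1}\prod_p\big(1+O(p^{-3/2})\big)$. We have $|\zeta(1+s_i)|\le\zeta(1+1/L)\lesssim L$. Also $\zeta(1+s)^{-1}\lesssim|s|$ for ${\rm Re}(s)\ge0$. For bounded $s$ this follows from the pole at $s=0$ and the absence of zeros, and for large $s$ it follows from the classical bound in \cite[\S 3.6]{Tit}.
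\end{proof}

\subsubsection{The mollified second moment}
The next result is \cite[Lemma 3]{You}, with the derivatives in its main term carried out.

\begin{lemma}[cf. \cite{You}]\label{Lem_second}
Fix $0<\theta<\hf$ and a real polynomial $P$ with $P(0)=0$ and $P(1)=1$. Let
$$M_P(s)=\sum_{n\le T^\theta}\frac{\mu(n)}{n^{s}}\,P\left(\frac{\log(T^\theta/n)}{\log T^\theta}\right).$$
Uniformly for bounded complex $\alpha$ and $\beta$,
$$\int_\R\Phi\Big(\frac tT\Big)\,\zeta\Big(\hf+\frac\alpha L+it\Big)\,\zeta\Big(\hf+\frac\beta L-it\Big)\,\big|M_P(\hf+it)\big|^2\,\d t=\Omega\,C(\alpha,\beta)+O(T/L),$$
where
$$C(\alpha,\beta)=1+\frac1\theta\int_0^1e^{-(\alpha+\beta)s}\,\d s\int_0^1\big(P'(x)-\alpha\theta P(x)\big)\big(P'(x)-\beta\theta P(x)\big)\,\d x .$$
\end{lemma}

In our case $\theta=\frac19$ and $P(x)=x^3$, so that $\int_0^1(P')^2=\frac95$, $\int_0^1PP'=\hf$ and $\int_0^1P^2=\frac17$. With $\lambda=(\alpha+\beta)/2$ we obtain
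\begin{equation}\label{Cformula}
e^{\lambda}\,C(\alpha,\beta)=e^\lambda+\frac{\sinh\lambda}{\lambda}\left(\frac{81}5-\lambda+\frac{\alpha\beta}{63}\right)=\cosh\lambda+\frac{\sinh\lambda}{\lambda}\left(\frac{81}5+\frac{\alpha\beta}{63}\right).
\end{equation}

\subsection{Proof of Theorem \ref{Thm3}}
For $|u|,|v|\le2$ put
$$F(t)=F_{u,v}(t):=\Phi(t/T)\,Z(t+hu)\,Z(t+hv)\,\big|M(\hf+it)\big|^2 .$$
The sum to be evaluated is $\sum_n\pi F(t_n)/\vartheta'(t_n)$. We first compute the integral of $F$, and then show that the sum agrees with it.

\subsubsection{The integral}
Apply the first expression in \eqref{FE} to $Z(t+hu)$ and the second one to $Z(t+hv)$. By \eqref{Stirling},
$$Z(t+hu)Z(t+hv)=e^{i\pi(u-v)}\big(1+O(1/L)\big)\,\zeta(\hf+ihu+it)\,\zeta(\hf-ihv-it).$$
The term $O(1/L)$ contributes $O(T/L)$ to the integral, by the Cauchy--Schwarz inequality and Lemma \ref{Lem_second} with $\beta=\overline\alpha$. For the main term we use Lemma \ref{Lem_second} and \eqref{Cformula} with $\alpha=2\pi iu$ and $\beta=-2\pi iv$. This yields
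\begin{equation}\label{integral}
\int_\R F(t)\,\d t=\Omega\,K(u,v)+O(T/L).
\end{equation}

\subsubsection{Poisson summation}
If $s$ is within $O(1/L)$ of the segment $\hf+i[T,2T]$, then $\zeta(s)=\sum_{n\le T}n^{-s}+O(T^{-1/2})$ by \cite[Theorem 4.11]{Tit}. Write both factors $Z$ in $F$ using the first expression in \eqref{FE}, replace $\zeta$ by this sum, and call the resulting function $F_1$. The convexity bound $\zeta(s)\lesssim T^{1/4+\varepsilon}$ and the trivial bound $|M(\hf+it)|^2\lesssim y$ show that
\begin{equation}\label{FF1}
F(t)-F_1(t)\lesssim T^{-1/4+1/9+\varepsilon}\lesssim T^{-1/8}.
\end{equation}
Explicitly,
\begin{equation}\label{F1}
F_1(t)=G(t)\,e^{2i\vartheta(t)}\sum_{n_1,n_2\le T}\ \sum_{l,m\le y}\frac{a(l)\,a(m)\,n_1^{-ihu}\,n_2^{-ihv}}{(l\,m\,n_1n_2)^{1/2}}\left(\frac{m}{l\,n_1n_2}\right)^{it},
\end{equation}
where
$$G(t):=\Phi(t/T)\exp\big(i\vartheta(t+hu)+i\vartheta(t+hv)-2i\vartheta(t)\big).$$
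By \eqref{Stirling} we have $G^{(r)}\lesssim T^{-r}$ for each fixed $r\ge0$. The absolute values of the coefficients in \eqref{F1} add up to $O(T^2)$. Poisson summation in the variable $(\vartheta(t)-\phi)/\pi-\hf$ gives
\begin{equation}\label{Poisson}
\sum_n\frac{\pi F_1(t_n)}{\vartheta'(t_n)}=\sum_{k\in\mathbb Z}(-1)^ke^{-2ik\phi}\,I_k,\qquad I_k:=\int_\R F_1(t)\,e^{2ik\vartheta(t)}\,\d t .
\end{equation}
Each $I_k$ is a linear combination of integrals $\int G(t)e^{i\psi(t)}\,\d t$ with
$$\psi(t)=2(k+1)\vartheta(t)+t\log\frac{m}{l\,n_1n_2},\qquad-\frac{19L}{9}\le\log\frac{m}{l\,n_1n_2}\le\frac L9 .$$

\subsubsection{The terms with $|k|\ge2$}
Here \eqref{Stirling} gives $|\psi'|\ge|k+1|\,L/4$ on $[T,2T]$, and $\psi^{(r)}\lesssim|k+1|\,T^{1-r}$ for $r\ge2$. Integrating by parts four times, we see that each integral is $O(T^{-3}k^{-4})$. Hence $\sum_{|k|\ge2}|I_k|\lesssim1$.

\subsubsection{The terms with $k=\pm1$}
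For $k=-1$ the function $\psi$ is linear. If $m\ne l\,n_1n_2$, then $|\psi'|\ge1/(2y)$, and four integrations by parts bound the integral by $O(T(y/T)^4)$. These terms contribute $O(1)$ in total. It follows that
$$I_{-1}\lesssim T\,|S|+1,\qquad S:=\sum_{m=l\,n_1n_2}\frac{a(l)\,a(m)\,n_1^{-ihu}\,n_2^{-ihv}}{m}.$$
The conditions $n_1,n_2\le T$ have been dropped, since they follow from $m\le y$. Note that $|hu|,|hv|<13/L$. Using \eqref{Mellin} with $A=14$ for both $a(l)$ and $a(m)$, we obtain the absolutely convergent expression
$$S=\iint\prod_p\Big(1+p^{-1-z_1-z_2}-p^{-1-z_2-ihu}-p^{-1-z_2-ihv}\Big)\,\d\kappa(z_1)\,\d\kappa(z_2).$$
By Lemma \ref{Lem_Euler} the product is $O(L|z_2|^2)$, so \eqref{Mellin} gives $S\lesssim1/L$. Together with \eqref{FF1}, this shows that
$$I_{-1}\lesssim T/L\qquad\text{and}\qquad\int_\R F_{u,v}(t)\,e^{-2i\vartheta(t)}\,\d t\lesssim T/L ,$$
uniformly in $u$ and $v$. For real $t$ the complex conjugate of $F_{u,v}(t)$ is $F_{\overline u,\overline v}(t)$. Hence the second bound also holds with $e^{2i\vartheta(t)}$ in place of $e^{-2i\vartheta(t)}$, and \eqref{FF1} gives $I_1\lesssim T/L$.

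\subsubsection{Conclusion}
Insert these estimates into \eqref{Poisson}. By \eqref{FF1}, we may replace $F_1$ by $F$ on the left-hand side and in $I_0$, at a cost of $O(T^{7/8})$. We arrive at the quadrature formula
$$\sum_n\frac{\pi F(t_n)}{\vartheta'(t_n)}=\int_\R F(t)\,\d t+O(T/L),$$
and the theorem follows from \eqref{integral}. \qed

\section{A positive proportion: proof of Theorem \ref{Thm1}}\label{Sec4}

\subsection{Preliminaries}
We need to know that the negative values of $\mc J(Y_n)$ are not concentrated on a sparse set of indices. For this we bound the fourth moment of
$$\|Y_n\|:=\max_{|u|\le2}|Y_n(u)|,$$
where the maximum is over complex $u$.

\subsubsection{The twisted fourth moment}
Let $\tau_{\alpha,\beta}(n):=\sum_{n_1n_2=n}n_1^{-\alpha}n_2^{-\beta}$. For a quadruple $\boldsymbol\beta=(\beta_1,\beta_2,\beta_3,\beta_4)$ of small complex numbers, let $\boldsymbol\beta':=(\beta_3,\beta_4,\beta_1,\beta_2)$ and define
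\begin{align*}
\mc A(\boldsymbol\beta)&:=\frac{\zeta(1+\beta_1+\beta_3)\,\zeta(1+\beta_1+\beta_4)\,\zeta(1+\beta_2+\beta_3)\,\zeta(1+\beta_2+\beta_4)}{\zeta(2+\beta_1+\beta_2+\beta_3+\beta_4)},\\
\mc B_{\boldsymbol\beta}(l)&:=\prod_{p^\nu\|l}\ \frac{\sum_{j\ge0}\tau_{\beta_1,\beta_2}(p^j)\,\tau_{\beta_3,\beta_4}(p^{j+\nu})\,p^{-j}}{\sum_{j\ge0}\tau_{\beta_1,\beta_2}(p^j)\,\tau_{\beta_3,\beta_4}(p^{j})\,p^{-j}} .
\end{align*}
The following is a special case of the main theorem of Bettin, Bui, Li and Radziwi\l\l\ \cite{BBLR}, which extends a result of Hughes and Young \cite{HY} to longer polynomials.

\begin{lemma}[cf. \cite{BBLR}]\label{Lem_fourth}
Fix $0<\eta<\frac14$ and a smooth function $\Psi$ supported in $[1,2]$. Let $D(s)=\sum_{n\le T^\eta}b(n)n^{-s}$, with real coefficients $b(n)\lesssim_\varepsilon n^\varepsilon$, and put
$$\mc S(\boldsymbol\beta):=\sum_{g\ge1}\ \sum_{(l,m)=1}\frac{b(gl)\,b(gm)}{g\,l\,m}\,\mc B_{\boldsymbol\beta}(l)\,\mc B_{\boldsymbol\beta'}(m).$$
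For complex $\alpha_1,\ldots,\alpha_4\lesssim1/L$, the integral
$$\mc I(\boldsymbol\alpha):=\int_\R\Psi\Big(\frac tT\Big)\,\big|D(\hf+it)\big|^2\prod_{j=1}^2\zeta(\hf+\alpha_j+it)\prod_{j=3}^4\zeta(\hf+\alpha_j-it)\,\d t$$
satisfies
$$\mc I(\boldsymbol\alpha)=\sum_{\boldsymbol\beta}\mc A(\boldsymbol\beta)\,\mc S(\boldsymbol\beta)\int_\R\Psi\Big(\frac tT\Big)\Big(\frac t{2\pi}\Big)^{\frac12\sum_j(\beta_j-\alpha_j)}\d t+O_\varepsilon\big(T^{\frac12+2\eta+\varepsilon}+T^{\frac34+\eta+\varepsilon}\big).$$
Here $\boldsymbol\beta$ runs over the six quadruples
\begin{gather*}
(\alpha_1,\alpha_2,\alpha_3,\alpha_4),\quad(-\alpha_3,-\alpha_4,-\alpha_1,-\alpha_2),\quad(-\alpha_3,\alpha_2,-\alpha_1,\alpha_4),\\
(-\alpha_4,\alpha_2,\alpha_3,-\alpha_1),\quad(\alpha_1,-\alpha_3,-\alpha_2,\alpha_4),\quad(\alpha_1,-\alpha_4,\alpha_3,-\alpha_2).
\end{gather*}
\end{lemma}

\subsubsection{An upper bound at the nodes}

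\begin{proposition}\label{Prop_fourth}
We have $\sum_n\omega_n\|Y_n\|^4\lesssim T$.
\end{proposition}

\begin{proof}
We first show that, uniformly for complex $|\alpha|\le4h$ and real $|\sigma|\le h$,
\begin{equation}\label{cont4}
\int_{9T/8}^{15T/8}\big|\zeta(\hf+\alpha+it)\,M(\hf+\sigma+it)\big|^4\,\d t\lesssim T .
\end{equation}
In Lemma \ref{Lem_fourth} take $D(s)=M(s+\sigma)^2$, so that $\eta=\frac29$ and the error term is $O(T)$. Choose $\Psi\ge0$ equal to $1$ on $[\frac98,\frac{15}8]$. The integral in \eqref{cont4} is at most $\mc I(\alpha,\alpha,\overline\alpha,\overline\alpha)$. Since $\mc I$ is holomorphic in the shifts, the maximum principle allows us to assume instead that $|\alpha_j|=4jh$ for $1\le j\le4$. Then $|\alpha_i\pm\alpha_j|\ge4h$ for $i\neq j$. Thus, in each of the six terms, $\mc A(\boldsymbol\beta)\lesssim L^4$ and the integral is $O(T)$. It remains to prove that $\mc S(\boldsymbol\beta)\lesssim L^{-4}$.

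\smallskip

We use \eqref{Mellin} with $A=110$, and write $w_i=z_i+\sigma$. Since $|\beta_j|<101/L$ and $|\sigma|<7/L$, we have ${\rm Re}(w_i+\beta_j)\ge1/L$. Moreover
$$b(n)=\iint\ \sum_{n_1n_2=n}\mu(n_1)\mu(n_2)\,n_1^{-w_1}n_2^{-w_2}\ \d\kappa(z_1)\,\d\kappa(z_2).$$
The inner sum is a multiplicative function of $n$. It is supported on cube-free integers, it is bounded at $p^2$, and it equals $-p^{-w_1}-p^{-w_2}$ at $p$. The denominator in the definition of $\mc B_{\boldsymbol\beta}(p^\nu)$ is the Euler factor of $\mc A(\boldsymbol\beta)$ at $p$, which is bounded away from zero. Hence, for $T$ large,
$$\mc B_{\boldsymbol\beta}(p)=p^{-\beta_3}+p^{-\beta_4}+O(p^{-3/4})\qquad\text{and}\qquad\mc B_{\boldsymbol\beta}(p^2)\lesssim p^{1/4},$$
and similarly for $\boldsymbol\beta'$. Represent $b(gl)$ with the variables $z_1,z_2$ and $b(gm)$ with the variables $z_3,z_4$. The sum over $g,l,m$ then becomes an absolutely convergent Euler product $\prod_pE_p$. Collecting the terms in which one of $g,l,m$ equals $p$ and the others equal $1$, we find
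$$E_p=1+\sum_{i=1}^2\sum_{j=3}^4\Big(p^{-1-w_i-w_j}-p^{-1-w_i-\beta_j}-p^{-1-w_j-\beta_i}\Big)+O(p^{-3/2}).$$
By Lemma \ref{Lem_Euler}, the product is $O\big(L^4|z_1z_2z_3z_4|^2\big)$. Integrating and using \eqref{Mellin}, we get $\mc S(\boldsymbol\beta)\lesssim L^4L^{-8}$. This proves \eqref{cont4}.

\smallskip

We now pass to the nodes. For $|u|\le2$, \eqref{FE} and \eqref{Stirling} give
$$|Y_n(u)|\lesssim\big|\zeta(\hf+it_n+ihu)\big|\,\big|M(\hf+it_n)\big| .$$
Apply the sub-mean value inequality to $|\zeta|^4$ and to $|M|^4$, on discs of radius $h$. If $|t-t_n|\le h$, the disc used for $\zeta$ lies within distance $4h$ of $\hf+it$. Therefore
$$\|Y_n\|^4\lesssim L^4\int_{|\alpha|\le4h}\int_{-h}^h\int_{t_n-h}^{t_n+h}\big|\zeta(\hf+\alpha+it)\,M(\hf+\sigma+it)\big|^4\,\d t\,\d\sigma\,\d^2\alpha ,$$
where $\d^2\alpha$ is the area measure. The intervals $[t_n-h,t_n+h]$ have bounded overlap and lie in $[\frac98T,\frac{15}8T]$. Summing over $n$ and using \eqref{cont4}, we obtain $\sum_n\|Y_n\|^4\lesssim L^4h^3T\lesssim TL$. The result follows from \eqref{weights}.
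\end{proof}

\subsection{Proof of Theorem \ref{Thm1}}

\subsubsection{The mean of the functional}
Let $\mc D:=\partial^3+\pi^2\partial$. By Cauchy's estimates, the formula in Theorem \ref{Thm3} can be differentiated in $u$ and $v$ for $u,v\in[-\hf,\hf]$. Hence
\begin{equation}\label{meanJ}
\sum_n\omega_n\,\mc J(Y_n)=\Omega\,\mc J_0+O(T/L),
\end{equation}
where
$$\mc J_0:=K(-\hf,\hf)+\frac1{5\pi^5}\int_{-1/2}^{1/2}\mc D_u\mc D_vK(u,v)\big|_{v=u}\,\d u .$$
We have $K(-\hf,\hf)=-1$, and $\mc D_u$ annihilates $\cos\pi(u-v)$. For the rest of $K$ we write
$$\frac{\sin\pi(u-v)}{\pi(u-v)}=\frac12\int_{-1}^1e^{i\pi\xi u}\,e^{-i\pi\xi v}\,\d\xi$$
and note that, for real $u$,
$$\big|\mc De^{i\pi\xi u}\big|^2=\pi^6\xi^2(1-\xi^2)^2,\qquad\big|\mc D\big(ue^{i\pi\xi u}\big)\big|^2=\pi^6\xi^2(1-\xi^2)^2u^2+\pi^4(1-3\xi^2)^2 .$$
Since $\int_0^1\xi^2(1-\xi^2)^2\,\d\xi=\frac8{105}$ and $\int_0^1(1-3\xi^2)^2\,\d\xi=\frac45$, it follows that
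\begin{align*}
\mc J_0&=-1+\frac1{5\pi^5}\left\{\frac{81}5\cdot\frac{8\pi^6}{105}+\frac{4\pi^2}{63}\left(\frac1{12}\cdot\frac{8\pi^6}{105}+\frac{4\pi^4}5\right)\right\}\\
&=-1+\frac{216\pi}{875}+\frac{8\pi^3}{99225}+\frac{16\pi}{1575}=-0.1900\ldots
\end{align*}

\subsubsection{Matching the endpoints}
Define
$$X_n(u):=\big|M(\hf+it_n)\big|\;Z\Big(\frac{g_n+g_{n+1}}2+\ell_nu\Big),$$
so that $[-\hf,\hf]$ corresponds exactly to $[g_n,g_{n+1}]$. By \eqref{Stirling}, both $t_n-g_n$ and $g_{n+1}-t_n$ equal $\frac h2(1+O(1/L))$. Thus $X_n(u)=Y_n\big(u+O(1/L)\big)$ for $|u|\le\frac32$. In this disc we therefore have
$$|X_n|\le\|Y_n\|\qquad\text{and}\qquad X_n-Y_n\lesssim\|Y_n\|/L .$$
Cauchy's estimates then give $\mc J(X_n)-\mc J(Y_n)\lesssim\|Y_n\|^2/L$. By \eqref{weights} and Proposition \ref{Prop_fourth}, we have $\sum_n\omega_n\|Y_n\|^2\lesssim T$. So \eqref{meanJ} also holds with $X_n$ in place of $Y_n$ and, for $T$ large,
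\begin{equation}\label{negative}
\sum_n\omega_n\,\mc J(X_n)\le-0.18\,\Omega .
\end{equation}

\subsubsection{Counting the intervals}
Let $\mc G$ be the set of indices with $\omega_n>0$ and $\mc J(X_n)\le-\frac1{10}$. From \eqref{defJ} we have $-\mc J(X_n)\le\|Y_n\|^2$. Hence \eqref{negative} and \eqref{weights} imply that
$$\sum_{n\in\mc G}\omega_n\|Y_n\|^2\ge0.18\,\Omega-\frac1{10}\sum_n\omega_n\ge0.07\,\Omega .$$
By the Cauchy--Schwarz inequality and Proposition \ref{Prop_fourth}, we get $\sum_{n\in\mc G}\omega_n\ge c_1T$ for an absolute constant $c_1>0$. By the same proposition, there is an absolute constant $B$ such that the indices with $\|Y_n\|>B$ have total weight at most $c_1T/2$. Since $\omega_n\lesssim1/L$, the set
$$\mc G':=\{n\in\mc G\,:\,\|Y_n\|\le B\}$$
has at least $c\,TL$ elements, for an absolute constant $c>0$.

\smallskip

If $n\in\mc G'$, then $[g_n,g_{n+1}]\subset[T,2T]$ and $X_n$ is a non-zero constant multiple of a rescaled copy of $Z$. Theorem \ref{Thm2} shows that $Z$ has exactly one zero in $[g_n,g_{n+1}]$, and that this zero is simple and interior. This proves the assertion about Gram's law.

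\subsubsection{Isolating the zero}
Let $\mc K$ be the set of holomorphic functions $X$ on the disc $|u|<\frac32$ that are real on the real axis and satisfy $|X|\le B$ and $\mc J(X)\le-\frac1{10}$. It contains $X_n$ for every $n\in\mc G'$. By Montel's theorem, $\mc K$ is compact in the topology of locally uniform convergence.

\smallskip

For $0<\delta<\hf$, say that $X\in\mc K$ is {\it $\delta$-regular} if it has exactly one zero in the rectangle $|{\rm Re}(u)|\le\hf+\delta$, $|{\rm Im}(u)|\le\delta$, and this zero lies in $(-\hf+\delta,\hf-\delta)$. This property persists when $\delta$ decreases. By Theorem \ref{Thm2}, every $X\in\mc K$ is $\delta$-regular for some $\delta$. The $\delta$-regular functions form an open subset of $\mc K$, by Hurwitz's theorem and the symmetry of the zeros under conjugation. By compactness, one value of $\delta$ works for all of $\mc K$. Applying this to $X_n$ for $n\in\mc G'$, and using \eqref{FE}, we obtain the rectangle in Theorem \ref{Thm1}. \qed

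\end{document}
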